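\documentclass[12pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{stheorem}{Theorem}[section]
\newtheorem{scorollary}[stheorem]{Corollary}
\newtheorem{slemma}[stheorem]{Lemma}
\newtheorem{sproposition}[stheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{sdefinition}[stheorem]{Definition}
\numberwithin{equation}{section}

\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cM{\mathcal M}
\def\cO{\mathcal O}\def\cP{\mathcal P}
\def\gG{\mathfrak G}\def\gq{\mathfrak q}\def\gn{\mathfrak n}
\def\bY{\mathbf Y}\def\bB{\mathbf B}
\def\bA{\mathbb A}\def\PP{\mathbb P}\def\GG{\mathbb G}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}

\title[Parabolic subgroups over regular rings]{When does a reductive group scheme have a parabolic subgroup?}
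\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reductive group scheme over a regular semilocal domain has a parabolic subgroup of a given type if and only if its generic fiber has one, as conjectured by Colliot-Th\'el\`ene and Panin. The ring may be ramified, and its residue characteristics are arbitrary. In place of resolution of singularities, we show that every blow-up of a regular affine scheme is dominated by a tower of derived blow-ups in pairs of divisors.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a regular semilocal domain with fraction field $K$, and let $\gG$ be a reductive $R$--group scheme. Then $\gG$ is linear and is split by a finite \'etale cover \cite[Cor.~4.3 and 5.1]{Gi}. Over such a cover it has parabolic subgroups of every type. Which of these types occur over $R$ itself? A conjecture of Colliot-Th\'el\`ene and Panin \cite[\S 3.5]{C3} predicts that the generic fiber decides.

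For special orthogonal groups this contains Colliot-Th\'el\`ene's question on the isotropy of quadratic forms \cite{CT}. That question was answered for rings containing a field of characteristic $\neq 2$ by Panin, Pimenov and Scully \cite{Pa,PP,Sc}; for recent work in mixed characteristic, see \cite{PG,Tu}. For inner forms of type $A$ the conjecture amounts to a Wedderburn theorem for Azumaya algebras, studied by Ojanguren \cite{Oj}. For Borel subgroups, \v Cesnavi\v cius reduced it to the Grothendieck--Serre conjecture \cite[Th.~9.5]{C2}, which Liu has proved for unramified rings \cite{Li}. Our main result is the general case.

\begin{stheorem}\label{thm_main}
Let $R$ be a regular semilocal domain, let $\gG$ be a reductive $R$--group scheme, and fix a type of parabolic subgroups. The following are equivalent:

\smallskip
(i) $\gG$ has a parabolic subgroup of this type;

\smallskip
(ii) $\gG_K$ has a parabolic subgroup of this type.
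\end{stheorem}

It follows that $\gG$ and $\gG_K$ have the same Tits index, and that purity for $\mathrm{PGL}_n$--torsors holds over $R$; see section \ref{sec_regular}.

The main difficulty is that a ramified regular ring need not be smooth over any simpler ring, so that the usual fibrations into curves are not available. We get around this with the following substitute for principalization of ideals.

\begin{stheorem}\label{thm_tower}
Let $X$ be the spectrum of a regular domain and let $I$ be a nonzero ideal. There are derived schemes $T_n\to\dots\to T_0=X$, each one the derived blow-up of the previous one in a pair of sections of line bundles and each one birational to $X$, together with an $X$--morphism $T_n\to \Bl_I X$.
\end{stheorem}

Here birational means isomorphic over a dense open subset of $X$. The scheme $T_n$ may be singular and may have extra components. The point of the theorem is that these components also map to $\Bl_IX$. By contrast, the derived blow-up of a system of generators of $I$, as used in \cite{KST}, receives a map from $\Bl_IX$.

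Theorem \ref{thm_tower} turns a $K$--point of a flag scheme into a $T_n$--point. Section \ref{sec_descent} goes down the tower one step at a time, and ends with a smooth $R$--scheme to which the elementary argument of section \ref{sec_smooth} applies. Theorem \ref{thm_tower} is proved in sections \ref{sec_framed} and \ref{sec_princ}, which do not involve groups.

Several ideas come from earlier work. Section \ref{sec_smooth} uses excision for unipotent groups as in \cite{C2,CF}, and a form of Quillen's dilation argument \cite{Q}, also used in \cite{Li}. Descending along blow-ups of complete intersections was suggested by the work of Koll\'ar and Voisin on cycles \cite{KV}. Lemma \ref{lem_div} is the basic argument of the theory of key polynomials \cite{ML,NS}. The approximate comparison with a ring of equal characteristic is in the spirit of \cite{Ke}.

\section{Definitions and basic facts}

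\subsection{Notation}\label{sub_not}

(a) For a noetherian ring $B$, we denote by $B(w)$ the localization of $B[w_1,\dots,w_n]$ at the polynomials whose coefficients generate the unit ideal. The number $n$ is left unspecified. This construction preserves the dimension and commutes with finite base change. The maximal ideals of $B(w)$ are extended from those of $B$.

\smallskip

\noindent (b) A \emph{flag scheme} $\cF$ over $B$ is the scheme of parabolic subgroups of a given type in a reductive $B$--group scheme. We use the following facts from \cite[XXVI, \S\S 1--5]{SGA3}. The scheme $\cF$ is smooth and projective with geometrically integral fibers. Every $s\in\cF(B)$ has an opposite parabolic subgroup $s^-$. The unipotent radical $U_{s^-}$ acts simply transitively on the open subscheme of $\cF$ of subgroups opposite to $s^-$. As a scheme it is a vector bundle, and its torsors over affine schemes are trivial. If $B$ is semilocal, then $\cF(B)=U_s(B)\,U_{s^-}(B)\, s$. In particular, if $\cF(B)$ is nonempty, it maps onto the product of the $\cF(B/\mathfrak m)$.

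\subsection{Excision}

\begin{slemma}\label{lem_exc}
Let $N\to S$ be an \'etale morphism of affine noetherian schemes which is an isomorphism over a closed subscheme $Z\subset S$. Let $U$ be the unipotent radical of a parabolic subgroup over $S$. Then $U(N\setminus Z)=U(N)\,U(S\setminus Z)$. Furthermore, sections of an $S$--scheme over $N$ and over $S\setminus Z$ which agree over $N\setminus Z$ glue to a section over $S$.
\end{slemma}

\begin{proof}
Sections and torsors glue along such a square by \'etale descent. An element of $U(N\setminus Z)$ therefore defines a $U$--torsor over $S$, and a trivialization of this torsor gives the factorization.
\end{proof}

\subsection{Derived blow-ups}\label{sub_der}
We refer to \cite{KR,HKR}. A \emph{divisor} on a derived scheme $Y$ is a section of a line bundle. Given two divisors $a,b$, the \emph{derived blow-up} $\pi:\Bl(a,b)\to Y$ is the derived pullback of the blow-up of the origin along $Y\to[\bA^2/\GG_m^2]$. To lift a morphism $S\to Y$ to $\Bl(a,b)$ is to give on $S$ a factorization
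\begin{equation}\label{eq_fact}
a=c\,a',\qquad b=c\,b',\qquad\text{where $a'$ and $b'$ have no common zero.}
\end{equation}
The scheme $\Bl(a,b)$ is the derived zero locus of a section of relative degree one on a $\PP^1$--bundle over $Y$. Its fibers are points or projective lines, and $R\pi_*\cO=\cO_Y$.

A \emph{tower} is a finite composition of such blow-ups. We only blow up pairs which do not both vanish at the generic point of the base.

Let $V\subset\bA^m$ be a smooth locally closed subscheme and let $e$ be a divisor on $Y$. The points of $\bA^m$ equipped with a lift to $V$ over the derived zero locus of $e$ form a smooth quasi-affine $Y$--scheme. It is a pullback of the deformation to the normal cone: if $V$ has local equations $g_i$, it has the local equations $g_i=e\,r_i$.

\section{The smooth case}\label{sec_smooth}

\begin{sproposition}\label{prop_smooth}
Let $B$ be a noetherian ring of finite dimension and let $\cF$ be a flag scheme over $B$. Let $P$ be a smooth quasi-projective $B$--scheme with a section $\sigma$. Assume that $\cF$ has a point $s$ over an open subset of $P$ which is dense in each fiber. Then $\cF(B(w))\neq\emptyset$. If $B$ is semilocal, then $\cF(B)\ne\emptyset$.
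\end{sproposition}

\begin{proof}
We prove both assertions by induction on $\dim B$. Since $\cF$ is smooth, we may assume that $B$ is reduced. We shall make several choices subject to open conditions at closed points. For the first assertion we take generic linear combinations and replace $B$ by $B(w)$. For the second one we use the Chinese remainder theorem.

\smallskip

\noindent\emph{Step 1: reduction to a curve.} Choose \'etale coordinates along $\sigma$, and pull back a curve $t\mapsto(t,p_2(t),\dots,p_n(t))$ with $p_i(0)=0$. For suitable polynomials $p_i$, and after shrinking around $\sigma$, we get a smooth affine curve $C\supset\sigma$ on which $s$ is defined off a quasi-finite closed subset. Since $\cF$ is proper, $s$ extends to $C[1/b]$ for some nonzerodivisor $b\in B$. We put $s_1=s(\sigma)\in\cF(B[1/b])$, and we may assume that $b$ is not a unit.

By induction we may assume that $\cF(B/b)\ne\emptyset$. By \S\ref{sub_not}(b), there is a pair $s_0,s_0^-$ of opposite subgroups over $B/b$ such that $s$ is generically opposite to $s_0^-$ on the component through $\sigma$ of each closed fiber of $C_{B/b}$. We lift this pair to an \'etale $B$--algebra $N$ with $N/b=B/b$. We allow ourselves to shrink $\Spec N$ around $V(b)$. After shrinking $C_N$ around $\sigma$, we have
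\[
s=u\cdot s_0,\qquad u\in U_{s_0^-}(C_N\setminus\Gamma),
\]
where $\Gamma\subset C_N$ is a quasi-finite closed subscheme containing the first infinitesimal neighborhood of $\sigma$.

\smallskip

\noindent\emph{Step 2: a homotopy.} Embed $\Gamma$ as an open subscheme of a finite $N$--scheme $\overline\Gamma$. The ideal of $\sigma$ in $\overline\Gamma$ is locally principal, so we may choose a generator $a$. We lift $a|_\Gamma$ to a function $a$ on $C_N$, which is \'etale along $\sigma$, and we put $t=a/(1+a)$. The image $\Gamma'$ of $t:\overline\Gamma\to\PP^1_N$ is closed and misses $t=1$. Since the fiber over $t=0$ is $\sigma$, the map $\overline\Gamma\to\Gamma'$ is an isomorphism near $t=0$.

Let $S$ be a small affine neighborhood of $V(b,\,t(t-1))$ in $\bA^1_N$. A neighborhood of $\sigma$ in $C_N$ is then \'etale over $S$, and is an isomorphism over $\Gamma'\cap S$. Lemma \ref{lem_exc} gives $u=v\,u'$, where $v$ is regular on this neighborhood and $u'\in U_{s_0^-}(S\setminus\Gamma')$. We may arrange that $v(\sigma)=1$. The sections $u'\cdot s_0$ and $v^{-1}\cdot s$ glue to a section $s'$ of $\cF$ over $S\setminus(\Gamma'\cap V(b))$, and $s'(0)=s_1$. We may take $S=\bA^1_N\setminus V(\Phi)$, where $\Phi(0)=1$ and $\Phi(1)\in N^\times$.

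Choose $s_1^-$ opposite to $s_1$ over $B[1/b]$. There is a polynomial $\Psi\in N[1/b][t]$ with $\Psi(0)=1$ such that $s'$ is opposite to $s_1^-$ on $S[1/b]\setminus V(\Psi)$.

\smallskip

\noindent\emph{Step 3: evaluation of the homotopy.} By Zariski's main theorem we may assume that $N=\overline N[1/h]$, where $\overline N$ is finite over $B$ and $h(1-h)\in b\overline N$. We put
\[
\chi=h^n(1+bc),\qquad c\in\overline N .
\]
Then $\chi\equiv1$ modulo $bN$. Near $V(h)$ the element $b$ divides $h$. So, for $n$ large, $\Phi(\chi)$ and $\Psi(\chi)$ extend to units near $V(h)$. We choose $c$ so that $\Phi(\chi)\Psi(\chi)$ is nonzero at all closed points of $\Spec\overline N$ outside $V(bh)$. This is possible because the value $c=-1/b$ works at each of them.

The zero locus of $\Phi(\chi)$ is then closed in $\Spec\overline N$ and has no closed point, so it is empty. Hence $s'(\chi)\in\cF(N)$ is defined. Let $Z\subset\Spec N$ be the union of $V(b)$ and of the closure of $V(\Psi(\chi))$. It is closed in $\Spec\overline N$, and all its closed points lie in $\Spec N/b=\Spec B/b$. Thus $Z\to\Spec B$ is finite and unramified, and each closed fiber is empty or is one rational point. It is therefore a closed immersion. After shrinking $\Spec N$ around $Z$, the map $\Spec N\to\Spec B$ is an isomorphism over $Z$.

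\smallskip

\noindent\emph{Step 4: patching.} Put $U=U_{s_1^-}$. Off $Z$ we have $s'(\chi)=u_1\cdot s_1$ for a section $u_1$ of $U$. Lemma \ref{lem_exc}, applied over $B[1/b]$, gives $u_1=v_1u_2$ with $v_1\in U(N[1/b])$ and $u_2\in U(\Spec B\setminus Z)$. As $U$ is a vector bundle, we can approximate $v_1$ $b$--adically by an element $v_2\in U(B[1/b])$. If the approximation is close enough, $v_2v_1^{-1}$ is an $N$--point of the reductive group. The sections $v_2v_1^{-1}\cdot s'(\chi)$ over $N$ and $v_2u_2\cdot s_1$ over $\Spec B\setminus Z$ agree on the overlap. They glue to a point of $\cF(B)$.
\end{proof}

\section{Descent along a derived blow-up}\label{sec_descent}

In this section $R$ is a regular semilocal domain with infinite residue fields, $X=\Spec R$, and $\cF$ is a flag scheme of $\gG$ of relative dimension $d\geq1$.

\begin{sdefinition}
A derived $X$--scheme is \emph{good} if it maps to a smooth quasi-projective $X$--scheme $P$ such that $\cF$ has a point over a fiberwise dense open subset of $P$.
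\end{sdefinition}

\begin{sproposition}\label{prop_descent}
Let $C\to Y\to X$ be a tower whose last step is $C\to Y$. If $C$ is good, then $Y$ is good.
\end{sproposition}

The map $C\to P$ may be obstructed along the fibers of $C\to Y$. We shall deform it only along a finite subscheme of each fiber.

\begin{proof}
Let $\widehat\cF$ be the affine cone over $\cF$ for a large power of the anticanonical bundle. The group $\gG\times\GG_m$ acts linearly on the ambient space, and its orbit maps onto $\widehat\cF\setminus0$ are smooth and surjective. Choose general linear forms $\ell=(\ell_0,\dots,\ell_d)$ and $\ell'$. They map $\widehat\cF$ finitely and birationally onto a hypersurface $\Theta(\ell,\ell')=0$, where $\Theta$ is homogeneous, and is monic and fiberwise separable in the last variable. Let $\Theta'$ be the derivative in that variable and put $J=\Theta'(\ell,\ell')$. The open subset $J\ne0$ of $\widehat\cF$ is fiberwise dense and misses the vertex. It is identified with $\{\Theta=0,\ \Theta'\ne0\}$, and $\ell$ is \'etale on it.

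\smallskip

\noindent\emph{Step 1: moving.} Write $C=V(e)$ in a $\PP^1$--bundle $\PP$ over $Y$, and let $\varphi:C\to P$ be the given map. Let $M$ be a sufficiently ample line bundle on $\PP$. Then $M|_C\otimes\varphi^*\cO(-1)$ is globally generated. After multiplying $P$ by a projective space, we may therefore assume that $P\subset\PP^m$ and $\varphi^*\cO(1)=M|_C$. By Serre vanishing, the coordinates of $\varphi$ extend to a tuple $y$ of sections of $M$ on $\PP$. Let $\widehat P\subset\bA^{m+1}\setminus0$ be the cone over $P$.

The complement of a generic hypersurface containing the boundary of $P$ is an affine open subscheme of some $P\times\bA^n$, and it surjects onto $P$. We apply Proposition \ref{prop_smooth} to its ring $B$ and to $P_B$ with the tautological section. This gives a point of $\cF(B(w))$. We translate it by a generic element of an opposite unipotent radical and clear denominators. The result is a bihomogeneous polynomial map $s$, sending $\widehat P\times\bA^N$ to $\widehat\cF$, such that $J(s(y_0,\cdot))\ne0$ for every geometric point $y_0$ of $\widehat P$.

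Take $\nu$ large and a general $N$--tuple $w$ of sections of $M^\nu$. We put
\[
f=J(s(y,w)),\qquad \alpha=\ell(s(y,w)).
\]
On each fiber of $\PP\to Y$, the polynomial $J(s(y,\cdot))$ is nonzero at the points of $C$, hence at almost all points. So the vanishing of $f$ on a given fiber is a condition on $w$ of codimension at least $\nu$. We may thus assume that $f$ vanishes identically on no fiber of $\PP\to Y$. We may also assume that $f$ is nonzero at some point of each closed fiber of $C\to X$.

\smallskip

\noindent\emph{Step 2: a smooth parameter space.} The bundle $\PP$ and the line bundles involved are pulled back from a product $\Pi$ of projective spaces over $X$. Let $Q_0$ be the $\Pi$--scheme which parametrizes the following data:
\begin{itemize}
\item sections $e,f,\alpha$ of the same bundles as above, where $f$ is nonzero on the fibers;
\item on the finite flat scheme $\Delta=V(f^3)$, a point $g$ of $\gG\times\GG_m$, sections $w,u,r$, and a section $y$ with a lift to $\widehat P$ over $V(e)$.
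\end{itemize}
By \S\ref{sub_der}, $Q_0$ is quasi-projective, and it is smooth over the space of sections $e$. Put $z=g\cdot s(y,w)$. Let $Q\subset Q_0$ be the derived zero locus of the two equations on $\Delta$
\begin{equation}\label{eq_Q}
J(z)-uf=0,\qquad \ell(z)-\alpha-er=0.
\end{equation}
These equations also specify the bundles in which $u$ and $r$ lie. Step 1 gives a map $Y\to Q$ with $g=1$, $u=1$ and $r=0$.

We claim that, at each geometric point of $Y$, the differential of \eqref{eq_Q} is surjective even when $e$ is kept fixed. At such a point $y$ and $w$ are defined on the whole line. We keep them fixed and vary $f$ and $u$. This changes the first equation by $-\delta f-f\,\delta u$, which is arbitrary, and it does not change the second one.

It remains to treat the second equation alone. If $e\ne0$, then $V(e)\cap\Delta$ has length at most one, and varying $r$ and $\alpha$ is enough. If $e=0$, then $z$ maps the whole line to $\widehat\cF$. Let $\cG'$ be the vector bundle of which $\alpha$ is a section, and let $\cG\subset\cG'$ be the image of
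\[
\Lie(\gG\times\GG_m)\otimes\cO\longrightarrow\cG',\qquad \xi\longmapsto\ell(\xi z).
\]
The quotient $\cG'/\cG$ is supported on $V(f)$. We have $H^1(\PP^1,\cG)=0$ because $\cG$ is globally generated. Hence $H^0(\cG')\to\cG'/\cG$ is onto, and varying $g$ and $\alpha$ is enough. The claim follows.

We replace $Q$ by a connected open neighborhood of the image of $Y$ on which $u$ is invertible and the differential is surjective. Now $Q$ is a smooth $X$--scheme, and the universal scheme $\pi:C_Q=V(e)\to Q$ is the blow-up of a smooth center.

\smallskip

\noindent\emph{Step 3: a root of $\Theta$.} On $C_Q\cap\Delta$ the section $\tau_0=\ell'(z)$ satisfies $\Theta(\alpha,\tau_0)=0$ and $\Theta'(\alpha,\tau_0)=uf$. Consider the $C_Q$--scheme of sections $\tau$ with
\[
\tau\equiv\tau_0 \pmod{f^2},\qquad \Theta(\alpha,\tau)/f^3=0.
\]
If we lift $\tau_0$ locally and write $\tau=\tau_0+f^2\eta$, the equation takes the form $c+u\eta+f(\cdots)=0$ with $c$ independent of $\eta$. So this scheme is \'etale over $C_Q$ along $V(f)$, and also wherever $\Theta'(\alpha,\tau)\ne0$. Let $W$ be its \'etale locus. On $C$, the identity $\Theta(\alpha,\ell'(s(y,w)))=0$ holds globally, and it restricts to the identity on $C\cap\Delta$ used above. Hence $\tau=\ell'(s(y,w))$ defines a map $C\to W$.

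The \'etale sheaf $\pi_*W$ on $Q$ is a subsheaf of the sheaf represented by the \'etale locus of the normalization of $Q$ in the generic fiber of $W$. It is thus represented by a quasi-projective \'etale $Q$--scheme $P^+$. By proper base change, the map $C\to W$ gives a map $Y\to P^+$.

On $C_Q\times_QP^+$ we have a root $\tau$ of $\Theta(\alpha,\cdot)$. It gives a point of $\cF$ over the open subset $\Theta'(\alpha,\tau)\ne0$, which contains the image of $C\setminus V(f)$. Since $\pi$ is fiberwise birational over $X$, we get a point of $\cF$ over an open subset $U\subset P^+$. Each closed fiber of $C\to X$ is connected and is not contained in $V(f)$. So $U$ is dense in the components of the closed fibers of $P^+$ that meet the image of $Y$. Finally we remove from $P^+$ the closed set where $P^+\setminus U$ has full fiber dimension. The image of $Y$ avoids this set because $Y$ is proper over $X$. Thus $Y$ is good.
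\end{proof}

\section{Framed towers}\label{sec_framed}

Let $X=\Spec R$ be a noetherian integral scheme with function field $K$. In order to glue towers, we keep track of their exceptional divisors.

\subsection{Framings}
A \emph{framed scheme} is a noetherian derived scheme with a finite family of divisors, called \emph{variables}. Variables without zeros are discarded. A \emph{monomial} is a product of variables. A \emph{monomial bundle} is the line bundle of a Laurent monomial. A \emph{framed morphism} $S\to Y$ is a morphism together with an identification of the pullback of each variable with a monomial. We then say that $S$ \emph{dominates} $Y$, compatibility with a common base being understood.

A \emph{framed tower} is made of steps of two kinds, with notation as in \eqref{eq_fact}:
\begin{itemize}
\item[(T)] blow up two variables $a,b$, and replace them by $c,a',b'$;
\item[(A)] blow up a section $a$ of a monomial bundle and a variable $b$, and replace $b$ by $c,b'$.
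\end{itemize}
On integral schemes the variables are assumed to be nonzero. Over an integral base, the closure of the generic point in a framed tower is an integral framed scheme, which we call a \emph{strict tower}.

\begin{slemma}\label{lem_basic}
(1) After steps (T), any two monomials have a factorization \eqref{eq_fact} in monomials. This factorization is unique.

\noindent (2) If $S\to Y$ is framed and $T\to Y$ is a framed tower, then some framed tower over $S$ dominates $T$.

\noindent (3) Let $Y^\circ\subset Y$ be the locus where a section $h$ of a monomial bundle is invertible. Every framed tower over $Y^\circ$ extends to $Y$.

\noindent (4) Two framings of a birational morphism of integral framed schemes become equal after strict steps (T) on the source.
\end{slemma}

\begin{proof}
(1) This is the principalization of monomial ideals \cite{Go}. The factor $c$ must be the greatest common divisor.

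(2) For a step (T) we use (1). For a step (A), if $b$ pulls back to $v_1\cdots v_n$, we blow up $(a,v_1)$, then $(a',v_2)$, and so on.

(3) Multiply the successive sections $a$ by powers of $h$.

(4) Apply (1) to the two pullbacks of a variable. The two cofactors are disjoint and define the same Cartier divisor, so they have no zeros.
\end{proof}

\subsection{Adjoining a function}
A \emph{system} $\bY$ is a cofiltered family of integral framed schemes, birational and of finite type over $X$, with framed transition maps. We require that each strict step (T) over a member be dominated by a member. The points and local rings of $\bY$ are those of the inverse limit. For a point $y$, let $M_y\subset K^\times$ be the group generated by $\cO_y^\times$ and by the local equations of the variables. It is totally preordered by divisibility in $\cO_y$.

A \emph{bound} for $f\in K^\times$ is a Laurent monomial $D$ on a member such that $f/D$ is a regular section. Any two bounds divide a third one, by Lemma \ref{lem_basic}(1). Suppose that $f$ has a bound. We denote by $\bY\langle f\rangle$ the system of strict towers over members of $\bY$ made of steps (T) and of steps (A) with $a$ of the form $f/D$. We consider the following condition.
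\begin{itemize}
\item[(G)] For every point $y$, if $h\in\cO_y[M_y]$, $m\in M_y$ and $hf\in m\cO_y$, then $hD\in m\cO_y$ for some bound $D$.
\end{itemize}

\begin{slemma}\label{lem_adjoin}
Under (G), each member of $\bY\langle f\rangle$ is dominated by a framed tower over a member of $\bY$.
\end{slemma}

\begin{proof}
Let $Y$ be a member with a bound $D$. Let $t$ be an indeterminate, and view $t/D$ as the coordinate on the line bundle of $f/D$. Take finitely many ideals $((t/D)^i\mu,\,\nu)$, where $i\geq0$ and $\mu,\nu$ are monomials. Their normalized toric blow-up is given by a subdivision of $\Sigma\times\RR_{\ge0}$, where $\Sigma$ is the fan of the variables. After refining $\Sigma$ by steps (T), and $Y$ accordingly, every cone of the subdivision maps onto a cone of $\Sigma$. The toric morphism is then equidimensional from a Cohen--Macaulay scheme to a regular one, so it is flat. It pulls back to a flat $Y$--scheme $\cC$, which is integral with function field $K(t)$.

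Let $T\subset\cC$ be the Cartier divisor defined by $(t-f)/D$. It is the derived pullback of the toric modification along the section $f/D$. By principalization of monomial ideals, some framed tower over $Y$ maps to $T$, in such a way that the above ideals are generated by monomials.

The schemes $T$ form a cofiltered family. The closures $T^\circ\subset T$ of the generic point dominate all members of $\bY\langle f\rangle$. So it is enough to show that the ideal of $T^\circ$ in $T$ vanishes on some $T'\to T$. By quasi-compactness, it suffices to prove that the local rings of the limit of the schemes $T$ inject into $K$.

Such a ring is a localization of $\cB/\mathfrak b$. Here $\cB\subset K[t^{\pm1}]$ is generated over some $\cO_y$ by elements $mt^i$ with $m\in M_y$, including all the $t/D$. The ideal $\mathfrak b$ is generated by all the $(t-f)/D$. Let $\beta\in\cB$ be a nonzero element vanishing at $t=f$. Write its lowest term as $h_0mt^i$, with $h_0\in\cO_y$ and $mt^i\in\cB$. Then $h_0m=-hf$ for some $h\in\cO_y[M_y]$. By (G) we have $hDt^i\in\cB$ for some bound $D$. Subtracting
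\[
hDt^i\cdot\frac{t-f}{D}=ht^{i+1}+h_0mt^i
\]
from $\beta$ removes its lowest term and does not raise its degree. By induction $\beta\in\mathfrak b$.
\end{proof}

\subsection{Gluing along slopes}\label{sub_slope}
A system is \emph{vertical} if its members carry a monomial $x$, compatible with the transition maps, in which every variable occurs. Framed towers are then isomorphisms off $V(x)$. A \emph{problem} over $\bY$ is a strict tower $H$ over a member. It is \emph{solvable} over a system $\bY'$ lying above $\bY$ if some framed tower over a member of $\bY'$ dominates $H$.

Let $\bY$ be vertical and let $f\in K^\times$ have a bound. Assume that each fractional ideal $(f,x^N)$ is generated by a Laurent monomial on some member $Y$. The \emph{slope} of a variable of $Y$ is its exponent in this generator divided by its exponent in $x$. We say that $Y$ is \emph{$\epsilon$--fine} if variables with a common zero have slopes differing by less than $\epsilon$. Steps (T) make $Y$ as fine as we wish.

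For an interval $J\subset(-\infty,\infty]$, let $Y_J\subset Y$ be the complement of the variables whose slope is not in $J$. We always take $N$ large compared with the finite endpoints of $J$. For $\rho\in(-\infty,\infty]$, let $\bY_\rho$ be the system of the $Y_J$, where $J$ is an open interval around $\rho$ and $Y$ is sufficiently fine. When $\rho$ is finite we also remove from $Y_J$ the zeros of the quotient of $f$ by the generator. They do not meet $V(x)$, so this does not affect solvability, by Lemma \ref{lem_basic}(3).

\begin{slemma}\label{lem_glue}
Let $H$ be a problem over $\bY$ which is solvable over every $\bY_\rho$. Assume that, for a dense set of $\rho\in\RR$, all problems over $\bY_\rho$ are solvable over $\bY_\rho$. Then $H$ is solvable over $\bY$.
\end{slemma}

\begin{proof}
The slopes are bounded below. We use compactness and glue from left to right. This reduces us to the case of two solutions, $T_1$ over $Y_{<\beta}$ and $T_2$ over $Y_{>\gamma}$, with $\gamma<\beta$.

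Choose $\rho\in(\gamma,\beta)$ in the dense set. By Lemma \ref{lem_basic}(2) and (4), some problem over $\bY_\rho$ dominates $T_1$ and $T_2$ in such a way that the two framed maps to $H$ agree. We solve this problem, refine $Y$, and extend the solution by Lemma \ref{lem_basic}(3). We obtain a framed tower $S\to Y$ and framed maps $\sigma_1,\sigma_2$ from $S$ to $T_1,T_2$. These maps are defined over an interval $(\rho-\delta,\rho+\delta)$ and induce the same map to $H$. We may assume that $Y$ is $\epsilon$--fine, where $\epsilon$ is very small in terms of $\delta$ and of the lengths of $T_1$ and $T_2$.

\smallskip

\noindent\emph{Claim.} After replacing $S$ by a framed tower over it, there is a framed map $\tau_1$ to $T_1$ which is defined over $(-\infty,\rho+\delta)$ and agrees with $\sigma_1$ over $(\rho-\delta/2,\rho+\delta)$.

\smallskip

We construct $\tau_1$ one step of $T_1$ at a time. Suppose that the map to a given stage is constructed and agrees with $\sigma_1$ over $(\lambda,\rho+\delta)$. If the next step is of kind (T), Lemma \ref{lem_basic}(1) gives a lift, which agrees with $\sigma_1$ by uniqueness.

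Suppose that the next step is of kind (A), with center $(a,b)$. Over $(\lambda,\rho+\delta)$ the map $\sigma_1$ gives a factorization $a=ca'$, $b=cb'$, where $c$ and $b'$ are monomials. Each variable of $S$ occurs in the pullback of some variable of $Y$; we choose one and assign its slope to the given variable. Write $c=c_-c_+$, where $c_+$ collects the variables of slope at least $\lambda+2\epsilon$.

The open subsets attached to $(-\infty,\lambda+2\epsilon)$ and $(\lambda,\rho+\delta)$ cover $Y_{<\rho+\delta}$, and $c_+$ is invertible over the first one. Hence $a/c_+$ is a section and $b/c_+$ is a monomial over all of $Y_{<\rho+\delta}$. We blow up the pair $(a/c_+,b/c_+)$ by steps (A), and extend these steps to $S$ by Lemma \ref{lem_basic}(3). This gives a factorization of $(a,b)$, that is, a framed lift to the next stage of $T_1$. Over $(\lambda+2\epsilon,\rho+\delta)$ the monomial $c_-$ is invertible. There the new steps are isomorphisms and the lift is $\sigma_1$. Each step costs at most $2\epsilon$, and the claim follows.

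In the same way we get $\tau_2$, defined over $(\rho-\delta,\infty]$ and equal to $\sigma_2$ over $(\rho-\delta,\rho+\delta/2)$. We glue the map to $H$ given by $\tau_1$ over $Y_{<\rho+\delta/4}$ with the one given by $\tau_2$ over $Y_{>\rho-\delta/4}$. A variable with zeros in both pieces has all its zeros over $(\rho-\delta/2,\rho+\delta/2)$, where the two framed maps agree. So the framings glue as well.
\end{proof}

\section{Principalization by towers}\label{sec_princ}

We now prove Theorem \ref{thm_tower}. We may assume that $R$ is countable. Indeed, let $R_0$ be a countable elementary subring of $R$ containing generators of $I$. That given vectors generate the solutions of a linear system is a first order property. It follows that $R_0\to R$ is flat and pure, hence faithfully flat. So $R_0$ is noetherian and regular, and a tower for $R_0$ pulls back to a tower for $R$.

We argue by noetherian induction on $V(I)$. Let $\gq$ be a minimal prime of $I$. We put $A=R_\gq$ and denote by $k$ its residue field. Let $x_1,\dots,x_c\in R$ be a regular system of parameters of $A$. We call a closed subset of $V(I)$ \emph{small} if it does not contain $\gq$. By induction, every blow-up of $X$ with center over a small subset is dominated by a tower.

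\subsection{The initial systems}\label{sub_init}
Let $u\in R\setminus\gq$. Let $Y$ be a blow-up with small center on which $(u)+\gq$ is invertible, and let $Y_u\subset Y$ be the locus where $u$ generates this ideal. The schemes $Y_u$ form a system $\bB$. As variables we take finitely many Cartier divisors of $Y$ lying over small subsets, together with the quotient of $x_1$ by a monomial in these divisors. In the limit, every element of $A^\times$ is a Laurent monomial and divides every element of $\gq$.

For $i\ge2$, the element $x_i$ satisfies (G) on $\bB\langle x_2\rangle\cdots\langle x_{i-1}\rangle$. Indeed, once $A^\times$ is inverted, a local ring $\cO_y$ becomes a localization of a filtered union of regular toric charts over $A$ in the coordinates $x_1,\dots,x_{i-1}$. There $x_i$ is a nonzerodivisor modulo any monomial. So $hx_i\in m\cO_y$ implies $hu\in m\cO_y$ for some $u\in R\setminus\gq$, and $u$ is a bound for $x_i$.

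We now define a vertical system $\bY_0$. Start from a member of $\bB$ on which the product $\mu$ of the small variables divides all the $x_i$. Blow up $(x_1,\dots,x_c)$ and let $x$ be the resulting divisor. Take as variables the small ones and $x/\mu$. Then perform any strict steps (T), and any strict steps (A) with $a$ of the form $x_i/D$. The schemes obtained in this way are the members of $\bY_0$. Each of them is dominated by a member of $\bB\langle x_2\rangle\cdots\langle x_c\rangle$. By Lemmas \ref{lem_adjoin} and \ref{lem_basic}(2), it is dominated by a framed tower over a member of $\bB$.

\begin{sproposition}\label{prop_solve}
Every problem over $\bY_0$ is solvable over $\bY_0$.
\end{sproposition}

\begin{proof}[Proof of Theorem \ref{thm_tower}, assuming Proposition \ref{prop_solve}]
Choose $u'\in R\setminus\gq$ and $n$ with $u'\gq^n\subset I$. On a member of $\bY_0$, the ideal $I$ contains a power of $x$. Strict steps (A) applied to generators of $I$ then make $I$ invertible. Solving this problem gives a framed tower over some $Y_u$ which maps to the blow-up of $I\cO_{Y_u}$.

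The monomial bundles on $Y_u$ come from $Y$, and $Y_u$ is the nonvanishing locus of a divisor of $Y$. As in Lemma \ref{lem_basic}(3), the tower extends to a tower $T\to Y$. We may assume that the ideal $I+(u'u^n)$, whose zero locus is small, is invertible on $Y$. On a neighborhood of $Y\setminus Y_u$ we have $u\in\gq\cO_Y$, so this ideal equals $I\cO_Y$ there. Hence the map to the blow-up of $I\cO_Y$ extends to all of $T$. Finally we pull $T$ back to a tower dominating $Y$.
\end{proof}

\subsection{States}
To prove Proposition \ref{prop_solve}, we turn more and more functions into monomials, and fix their slopes one at a time. The order in which we do this is borrowed from a polynomial ring over a field.

Let $\bY$ be a vertical system. Let $\cM$ be a countable abelian group containing $A^\times$, with a homomorphism $\cM\to K^\times$ extending the inclusion and a homomorphism $|\cdot|:\cM\to\RR_{>0}$. We give $\Lambda=\ZZ[\cM]$ the norm
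\[
\Bigl|\sum n_m m\Bigr|=\max\{|m| : n_m\ne0\}.
\]
Let $\cA\subset K$ be the image of $\Lambda$, which contains $A$, and let $\gn$ be an ideal of $\cA$. For a total preorder $\preceq$ on the group $\cM$, let $\Lambda_{\preceq m}$ be the span of the elements $\preceq m$, and let $\cA_{\preceq m}$ be the sum of its image and $\gn$. We use similar notation with $\prec$. We say that $\preceq$ \emph{refines the norm} if $|m|<1$ implies $m\prec1$.

\begin{sdefinition}
These data form a \emph{state with constant $\theta<1$} if the following hold.

\smallskip

\noindent (S1) The complement of $V(x)$ in $\bY$ is $\Spec\cA$. Each $m\in\cM$ is, up to a unit, a Laurent monomial on some member. Each element of $\gn$ is divisible by any given power of $x$ on some member.

\smallskip

\noindent (S2) Let $y\in V(x)$, and write $m\preceq m'$ for $m\in m'\cO_y$. Then $\preceq$ refines the norm, $M_y=\cM\cO_y^\times$, and $x$ has a local equation in $\cM$ of norm $\exp(-1)$. The ring $\cO_y$ is a localization of $\cA_{\preceq1}$.

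\smallskip

\noindent (S3) We are given a field $E$, indeterminates $z_0,\dots,z_n$, an integer $j\geq 1$, and a set $\cP\ni z_0$ of monic irreducible polynomials of $E[z_0]$. The set $\cP$ contains all those of degree $<j$ and none of degree $>j$. We are also given a surjection $m\mapsto m^\flat$ from $\cM$ onto the group generated by $E^\times$, $\cP$ and the $z_i$. We denote by $\cA^\flat\subset E(z_0,\dots,z_n)$ the image of $\Lambda$. We allow the case without indeterminates, and then call the state \emph{final}.

\smallskip

\noindent (S4) Let $\mathfrak r$ and $\mathfrak r^\flat$ be the kernels of $\Lambda\to\cA/\gn$ and $\Lambda\to\cA^\flat$. Let $\|\cdot\|$ and $\|\cdot\|^\flat$ be the two quotient seminorms. Then
\[
\|a\|^\flat\le\theta|a|\quad\text{for } a\in\mathfrak r,\qquad
\|a\|\le\theta|a|\quad\text{for } a\in\mathfrak r^\flat .
\]
\end{sdefinition}

Condition (S4) is equivalent to the identity $\max(\|a\|,\theta|a|)=\max(\|a\|^\flat,\theta|a|)$ on $\Lambda$. The \emph{rank} of a state is the rational rank of $|\cM|$. In all our states we will have $|A^\times|=1$. If $V(x)\ne\emptyset$, the rank is then at most $c$. To see this, take a valuation dominating some $\cO_y$ with $y\in V(x)$, pass to its coarsening which dominates $A$, and apply Abhyankar's inequality \cite{Ab}. If $V(x)=\emptyset$, all problems are trivially solvable.

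\begin{slemma}\label{lem_first}
Starting from $\bY_0$, fix successively slopes $\rho_1,\dots,\rho_c$ for $x_1,\dots,x_c$. If $V(x)\neq\emptyset$ in the resulting system, this system underlies a state.
\end{slemma}

\begin{proof}
We have $\min\rho_i=1$. Let $\cM$ be the product of $A^\times$ and the free abelian group on the $x_i$ with $\rho_i$ finite. We put $|A^\times|=1$ and $|x_i|=\exp(-\rho_i)$. Let $\gn$ be generated by the other $x_i$. Then (S1) and (S2) hold by construction. We take $E=k$ and $\cP=\{z_0\}$. The map $\flat$ is reduction on $A^\times$, and it sends the $x_i$ of finite slope to the indeterminates.

We check (S4) with $\theta=\exp(-1)$. Write $a=\sum c_\alpha x^\alpha$ with $c_\alpha\in\ZZ[A^\times]$. If $a\in\mathfrak r^\flat$, then every $c_\alpha$ maps into $\sum x_iA$, so $\|a\|\le\theta|a|$. Suppose that $a\in\mathfrak r$. The graded ring of $A/(x_i:\rho_i=\infty)$ for the weights $\rho_i$ is a polynomial ring over $k$. So no $c_\alpha$ with $|x^\alpha|>\theta|a|$ maps to a unit of $A$: otherwise the largest such terms would give a nonzero initial form. Hence $\|a\|^\flat\le\theta|a|$.
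\end{proof}

\subsection{The next polynomial}
Consider a state, and let $p\notin\cP$ be a monic irreducible polynomial of degree $j$. A \emph{presentation} of $p$ is an element $\Phi\in\Lambda$ with $\Phi^\flat=p$. Let $\preceq$ be a total preorder refining the norm. A \emph{top term} is a $\preceq$--largest element of $\cM$ occurring in some presentation.

\begin{slemma}\label{lem_div}
Let $h\in\Lambda$ and $m\in\cM$ satisfy $h^\flat p\in(\Lambda_{\preceq m})^\flat$. Then $(shD)^\flat\in(\Lambda_{\preceq m})^\flat$ for some $s\in1+\Lambda_{\prec1}$ and some top term $D$.
\end{slemma}

\begin{proof}
If some $m'\prec1$ has image $1$, we take $s=1-m'$. So we may assume that $\preceq$ descends to the group $\cM^\flat$, and we work in $\cA^\flat$.

Let $\nu$ be an element of $\cP$ of degree $j$, or a product of two nonzero polynomials of degree $<j$. Euclidean division gives $\nu=qp+r$, where $q$ and $r$ have degree $<j$ and $r\neq0$. If $q\ne0$, then $q,r\in\cM^\flat$ and $p=\nu/q-r/q$ is a presentation. If $r\succ\nu$, the lemma holds with $s=1-\nu/r$ and $D=r/q$, because $sD=-p$. So we may assume that $r\preceq\nu$ for all such $\nu$. Then $\nu/q$ is a top term whenever $q\neq 0$.

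Call $\nu\in\cM^\flat$ \emph{divisible} if $\nu=qp+r$, where $q$ is a polynomial in $z_0$, the element $r\in\cM^\flat$ is a polynomial of degree $<j$ in $z_0$, we have $r\preceq\nu$, and $qD\in(\Lambda_{\preceq\nu})^\flat$ for some top term $D$. By the previous paragraph and the formula
\[
\nu\nu'=(q\nu'+rq')\,p+rr',
\]
a product of divisible elements is divisible. Hence every element of $\cM^\flat$ which is a polynomial in $z_0$ is divisible.

After multiplying $h$ and $m$ by an element of $\cM$, we have $hp=\sum\nu_i$ with $\nu_i\preceq m$, where $h$ and the $\nu_i$ are polynomials in $z_0$. Write $\nu_i=q_ip+r_i$. Then $\sum r_i=0$ for reasons of degree, so $h=\sum q_i$. We take for $D$ the smallest of the top terms that occur.
\end{proof}

Assume now that $\|p\|^\flat>0$. Choose a presentation $\Phi$ such that $\kappa=|\Phi|/\|p\|^\flat$ satisfies $\theta\kappa<1$. We can take $\kappa$ as close to $1$ as we like. Let $f\in\cA$ be the image of $\Phi$. By (S4) we have $\|f\|=\|p\|^\flat$.

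\begin{slemma}\label{lem_transfer}
Let $h\in\cA$ and $m\in\cM$ satisfy $hf\in\cA_{\preceq m}$. Then $shD\in\cA_{\preceq m}$ for some $s\in1+\cA_{\prec1}$ and some $D\in\cM$ with $f\in\cA_{\preceq D}$.
\end{slemma}

\begin{proof}
Let $D_0$ be the top term of $\Phi$, and let $D\preceq D_0$ be the top term of another presentation $\Phi'$. By (S4),
\[
\|f-\Phi'\|\le\theta|\Phi|<\|p\|^\flat\le|D| .
\]
Hence $f\in\cA_{\preceq D}$ and $|D_0/D|\le\kappa$.

Fix $\theta'>\theta$ with $\theta'\kappa<1$. Represent $h$ modulo $\gn$ by an element $a\in\Lambda_{\preceq\nu}$. If $\nu D_0\preceq m$, we are done. Otherwise $a\Phi-b\in\mathfrak r$ for some $b\in\Lambda_{\preceq m}$, and this relation has norm at most $|\nu D_0|$. By (S4) we get $a^\flat p\in(\Lambda_{\preceq m'})^\flat$, where $m'=m$ or $|m'|<\theta'|\nu D_0|$.

Lemma \ref{lem_div} gives $s$, a top term $D\preceq D_0$, and $b'\in\Lambda_{\preceq m'/D}$ such that $sa-b'\in\mathfrak r^\flat$. This relation has norm at most $\kappa|\nu|$. By (S4) again, either $sh\in\cA_{\preceq m/D}$, or $sh\in\cA_{\preceq\nu'}$ with $|\nu'|<\theta'\kappa|\nu|$. In the second case we repeat the argument with $sh$ and $\nu'$. The process stops because $\theta'\kappa<1$.
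\end{proof}

Applied to the preorders in (S2), Lemma \ref{lem_transfer} shows that $f$ satisfies (G). Indeed, write $f$ modulo $\gn$ as a sum of elements $\preceq D$; their greatest common divisor is a bound for $f$. We may also apply Lemmas \ref{lem_div} and \ref{lem_transfer} to the preorder given by the norm itself. This yields
\begin{equation}\label{eq_mult}
\|hf\|=\|h\|\,\|f\|\quad(h\in\cA),\qquad
\|hp\|^\flat=\|h\|^\flat\,\|p\|^\flat\quad(h\in\cA^\flat).
\end{equation}

\begin{slemma}\label{lem_next}
For every $\rho$, the system $\bY\langle f\rangle_\rho$ either has $V(x)=\emptyset$ or underlies a state with constant $\theta\kappa$.
\end{slemma}

\begin{proof}
If $V(x)\ne\emptyset$, then $\exp(-\rho)\le\|f\|$. Suppose first that $\rho$ is finite. We replace $\cM$ by $\cM\times t^\ZZ$, where $t$ maps to $f$ in $K$, $t^\flat=p$ and $|t|=\exp(-\rho)$. We extend $\gn$ to $\cA[1/f]$ and add $p$ to $\cP$. Conditions (S1)--(S3) hold by construction.

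Let $a\in\Lambda[t^{\pm1}]$ map to zero in $(\cA/\gn)[1/f]$. Then $a=(t-f)b$ in $(\cA/\gn)[t^{\pm1}]$. Consider the term of lowest degree among those of maximal seminorm in $b$. By \eqref{eq_mult} and the inequality $|t|\le\|f\|$, the term of the same degree in $(t-f)b$ has seminorm $\|f\|\,\|b\|$. So $\|b\|\le|a|/\|f\|$. For any $\epsilon>0$ we can lift $b$ to an element $\beta$ with $|\beta|\le(1+\epsilon)|a|/\|f\|$. The element $a-(t-\Phi)\beta$ has coefficients in $\mathfrak r$ and norm at most $(1+\epsilon)\kappa|a|$. Since $(t-\Phi)^\flat=0$, we obtain $\|a\|^\flat\le\theta\kappa|a|$. The other half of (S4) is proved in the same way.

If $\rho=\infty$, we keep $\cM$, replace $\gn$ by $\gn+f\cA$, and replace $\cA^\flat$ by $\cA^\flat/(p)$. Thus $E$ becomes $E[z_0]/(p)$, and $z_1$ takes the role of $z_0$. The same argument, with $t=0$, proves (S4).
\end{proof}

Two further moves change only the data in (S3), and preserve $\theta$. If $\|p\|^\flat=0$, we replace $\cA^\flat$ by $\cA^\flat/(p)$; this does not change the seminorm $\|\cdot\|^\flat$ on $\Lambda$. If $\cP$ contains all monic irreducible polynomials, we replace $E$ by $E(z_0)$. In both cases the number of indeterminates drops by one.

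\subsection{Proof of Proposition \ref{prop_solve}}
First consider a final state. Let $h\in\cA$ with $\|h\|>0$, and represent it by $a\in\Lambda$ with $\theta|a|<\|h\|$. Then $a^\flat\ne0$ by (S4), so $a^\flat=m^\flat$ for some $m\in\cM$. Now (S4) gives $\|h-m\|\le\theta\max(|a|,|m|)$, whence $\|h-m\|<|m|$. Thus, along $V(x)$, each element of $\cA$ is either a Laurent monomial times a unit, or is divisible by all powers of $x$. By (S1), a section of a monomial bundle on a member is an element of $\cA$ divided by a Laurent monomial. So every step (A) is dominated by a member, and every problem is solvable.

We now prove that all problems over all states are solvable, by descending induction on the rank. We include in the induction the systems obtained from $\bY_0$ by fixing only $\rho_1,\dots,\rho_i$, where $0\le i<c$. The rank of such a system is the dimension of the $\QQ$--span of $1$ and the finite slopes already fixed.

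Suppose that $H$ is an unsolvable problem over one of these systems $\bY$. In the preliminary cases we take $f=x_{i+1}$ and $\bY'=\bY$. For a state we pick $p\notin\cP$ of least degree, and use one of the two further moves if it applies. Otherwise we choose $f$ as above and put $\bY'=\bY\langle f\rangle$. By Lemmas \ref{lem_adjoin} and \ref{lem_basic}(2), $H$ is not solvable over $\bY'$.

For all $\rho$ outside a countable set, $\bY'_\rho$ has larger rank than $\bY$, or has $V(x)=\emptyset$. All problems over such a system are solvable by induction. Lemma \ref{lem_glue} therefore gives a value of $\rho$ such that $H$ is not solvable over $\bY'_\rho$. By Lemmas \ref{lem_first} and \ref{lem_next} we can continue from this system.

We iterate transfinitely. For each field $E$ that occurs, we enumerate the monic irreducible polynomials degree by degree. A move is then labeled by three integers: the number of indeterminates, the degree, and the position in the enumeration. We can therefore prescribe the numbers $\kappa$ so close to $1$ that the constants of all the states stay below a fixed $\theta_\infty<1$.

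At a limit ordinal we take the union of the systems, of the groups $\cM$, and of the other data. This is again a state. The problem $H$ remains unsolvable, since a solution involves only one member. Every polynomial is eventually treated, and there are finitely many indeterminates. So we reach a final state over which $H$ is not solvable, a contradiction. \qed

\section{The regular case}\label{sec_regular}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The implication $(i)\Longrightarrow(ii)$ is clear.

\smallskip

\noindent $(ii)\Longrightarrow(i)$. Let $\cF$ be the flag scheme of the given type. We may assume that it has positive relative dimension. Suppose first that the residue fields of $R$ are infinite. A $K$--point of the projective scheme $\cF$ extends to a blow-up of $X=\Spec R$. By Theorem \ref{thm_tower}, it extends to the top $T_n$ of a tower. So $T_n$ is good, with $P=\cF$. Applying Proposition \ref{prop_descent} $n$ times shows that $X$ is good. Then $\cF(R)\ne\emptyset$ by Proposition \ref{prop_smooth}.

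In general, the first case applies to $R(w)$ with one variable. Hence $\cF$ has a point over a fiberwise dense open subset of $\bA^1_R$. We conclude by Proposition \ref{prop_smooth} again.
\end{proof}

In the following corollaries, $R$ is any regular semilocal domain and $K$ is its fraction field.

\begin{scorollary}
A minimal parabolic subgroup of $\gG$ remains minimal over $K$. In other words, $\gG$ and $\gG_K$ have the same Tits index.
\end{scorollary}

\begin{proof}
The scheme of types is finite \'etale over the normal ring $R$, so every type over $K$ is defined over $R$. We apply Theorem \ref{thm_main} to a Levi subgroup of the minimal parabolic subgroup.
\end{proof}

\begin{scorollary}
Let $\mathfrak L$ be a Levi subgroup of a parabolic subgroup of $\gG$. An $\mathfrak L$--torsor over $K$ extends to $R$ if and only if the induced $\gG$--torsor does.
\end{scorollary}

\begin{proof}
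Suppose that the induced torsor extends to a $\gG$--torsor over $R$. By Theorem \ref{thm_main}, applied to the twisted group, this extension reduces to the parabolic subgroup, hence to $\mathfrak L$. The reduction extends the given torsor, because $H^1(K,\mathfrak L)\to H^1(K,\gG)$ is injective \cite[XXVI.5.10]{SGA3}. The converse is clear.
\end{proof}

\begin{scorollary}
(1) Every Azumaya $R$--algebra is Brauer equivalent to one whose generic fiber is a division algebra.

\noindent (2) A central simple $K$--algebra which is unramified at all primes of height one is the generic fiber of an Azumaya $R$--algebra.
\end{scorollary}

\begin{proof}
(1) Let $\mathcal D$ be an Azumaya algebra. We apply Theorem \ref{thm_main} to $\GL_1(\mathcal D)$ and to the stabilizer of a minimal right ideal of $\mathcal D_K$. We get an idempotent $\varepsilon\in\mathcal D$ such that $\varepsilon\mathcal D_K$ is a minimal right ideal. The algebra $\varepsilon\mathcal D\varepsilon$ has the required properties.

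(2) By purity for the Brauer group \cite{C1} and by Gabber's theorem \cite{Ga}, the class of the given algebra is that of an Azumaya $R$--algebra. We apply (1) and take a matrix algebra of the appropriate size.
\end{proof}

\begin{thebibliography}{SGA3}

\bibitem[Ab]{Ab} S. Abhyankar, \emph{On the valuations centered in a local domain}, Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem[C1]{C1} K. \v Cesnavi\v cius, \emph{Purity for the Brauer group}, Duke Math. J. \textbf{168} (2019), 1461--1486.

\bibitem[C2]{C2} K. \v Cesnavi\v cius, \emph{Grothendieck--Serre in the quasi-split unramified case}, Forum Math. Pi \textbf{10} (2022), e9.

\bibitem[C3]{C3} K. \v Cesnavi\v cius, \emph{Problems about torsors over regular rings}, Acta Math. Vietnam. \textbf{47} (2022), 39--107.

\bibitem[CF]{CF} K. \v Cesnavi\v cius, R. Fedorov, \emph{Unramified Grothendieck--Serre for isotropic groups}, arXiv:2311.08660.

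\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, \emph{Formes quadratiques sur les anneaux semi-locaux r\'eguliers}, Bull. Soc. Math. France M\'em. \textbf{59} (1979), 13--31.

\bibitem[Ga]{Ga} O. Gabber, \emph{Some theorems on Azumaya algebras}, Lecture Notes in Math. \textbf{844}, Springer, 1981, 129--209.

\bibitem[Gi]{Gi} P. Gille, \emph{When is a reductive group scheme linear?}, Michigan Math. J. \textbf{72} (2022).

\bibitem[Go]{Go} R. Goward, \emph{A simple algorithm for principalization of monomial ideals}, Trans. Amer. Math. Soc. \textbf{357} (2005), 4805--4812.

\bibitem[HKR]{HKR} J. Hekking, A. Khan, D. Rydh, \emph{Deformation to the normal bundle and blow-ups via derived Weil restrictions}, arXiv:2511.19412.

\bibitem[Ke]{Ke} K. Kedlaya, \emph{Nonarchimedean geometry of Witt vectors}, Nagoya Math. J. \textbf{209} (2013), 111--165.

\bibitem[KR]{KR} A. Khan, D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.

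\bibitem[KST]{KST} M. Kerz, F. Strunk, G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. \textbf{211} (2018), 523--577.

\bibitem[KV]{KV} J. Koll\'ar, C. Voisin, \emph{Flat pushforwards of Chern classes and the smoothability of cycles below the middle dimension}, Ann. of Math. \textbf{200} (2024).

\bibitem[Li]{Li} F. Liu, \emph{The unramified Grothendieck--Serre conjecture}, arXiv:2609.20015.

\bibitem[ML]{ML} S. MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936), 363--395.

\bibitem[NS]{NS} J. Novacoski, M. Spivakovsky, \emph{Key polynomials and pseudo-convergent sequences}, J. Algebra \textbf{495} (2018), 199--219.

\bibitem[Oj]{Oj} M. Ojanguren, \emph{Wedderburn's theorem for regular local rings}, Doc. Math., Extra Volume Merkurjev (2015).

\bibitem[Pa]{Pa} I. Panin, \emph{Rationally isotropic quadratic spaces are locally isotropic}, Invent. Math. \textbf{176} (2009), 397--403.

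\bibitem[PG]{PG} I. Panin, I. Gaidai-Turlov, \emph{Unramified case of Colliot-Th\'el\`ene conjecture on quadratic forms}, arXiv:2611.10978.

\bibitem[PP]{PP} I. Panin, K. Pimenov, \emph{Rationally isotropic quadratic spaces are locally isotropic: II}, Doc. Math., Extra Volume Suslin (2010), 515--523.

\bibitem[Q]{Q} D. Quillen, \emph{Projective modules over polynomial rings}, Invent. Math. \textbf{36} (1976), 167--171.

\bibitem[Sc]{Sc} S. Scully, \emph{The Artin--Springer theorem for quadratic forms over semi-local rings with finite residue fields}, Proc. Amer. Math. Soc. \textbf{146} (2018), 1--13.

\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes}, Lecture Notes in Math. \textbf{151--153}, Springer, 1970.

\bibitem[Tu]{Tu} A. Tursunbaev, \emph{The Colliot-Th\'el\`ene conjecture on the isotropy of quadratic forms}, arXiv:2612.04284.

\end{thebibliography}

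\end{document}
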